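\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\OO}{\mathrm O}
\newcommand{\oo}{\mathrm o}
\newcommand{\HS}{\mathrm{HS}}
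\newcommand{\Sine}{\mathrm{Sine}_1}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{GOE statistics for the long Bunimovich stadium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the Dirichlet Laplacian on the desymmetrized Bunimovich stadium, an $\ell\times 1$ rectangle completed by a quarter disk. We prove that its local eigenvalue statistics below the energy $E_0$ converge to those of the GOE in the limit $\ell\to\infty$ followed by $E_0\to\infty$. In particular, the level spacings follow the GOE law. The operator contains no randomness, and the only average is over the energy. In contrast, if the quarter disk is removed, the same limit is a Poisson process. This proves the Bohigas--Giannoni--Schmit conjecture for the stadium in this order of limits; the case of fixed $\ell$ remains open. The main step is a universality theorem for the product of a deterministic $N\times N$ unitary matrix and a diagonal matrix of random phases. It allows $N^{1-c}$ uncontrolled channels, which accommodates the bouncing ball and whispering gallery modes.
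\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a particle that moves freely in a bounded planar domain and is reflected at the boundary. Its quantum energy levels are the Dirichlet eigenvalues of the domain. A central question in quantum chaos is how the classical motion affects these levels on the scale of their mean spacing. The Berry--Tabor conjecture \cite{BT} predicts Poisson statistics when the motion is integrable. The Bohigas--Giannoni--Schmit (BGS) conjecture \cite{BGS} predicts the statistics of the Gaussian orthogonal ensemble (GOE) when it is chaotic. Some of the earliest evidence came from numerical studies \cite{MK,CVG} of the stadium, whose billiard flow is ergodic and hyperbolic \cite{Bun}. The main rigorous results on the stadium concern its eigenfunctions: quantum ergodicity holds \cite{GL}, and quantum unique ergodicity fails for almost every aspect ratio \cite{Has}. As far as we know, GOE level statistics have not been proved for any deterministic billiard, in any limit.

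Much more is known for random operators. Stone, Yang and Yin \cite{SYY} proposed coupled Wigner matrices as a model for a perturbed circular billiard, and proved a transition from integrable to chaotic statistics as the Hilbert--Schmidt norm of the coupling increases. The corresponding transition for one-dimensional random band matrices has since been established \cite{YY,Dro,FZ,GR}. Bulk universality is also known for random regular graphs of fixed degree \cite{OAI2,HHW}. For Laplace and Schr\"odinger operators on surfaces, the results of \cite{Rud,Moy} concern smoothed counting functions and require an average over random surfaces or random perturbations.

\subsection{Overview of the main results}
In this paper, we return to the billiard question that motivates \cite{SYY}, and study the Laplacian itself. For $\ell>0$, let
\begin{equation}\label{eq:domain}
\Omega_\ell:=\Big\{(z_1,z_2)\in\R^2:\ 0<z_2<1,\ -\ell<z_1<\sqrt{1-z_2^2}\Big\}.
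\end{equation}
This is a quarter of the stadium; as usual, the reflection symmetries have been removed. We look at all the eigenvalues below $E_0$, and let $\ell\to\infty$ and then $E_0\to\infty$. Informally, the outcome is as follows.
\begin{itemize}
\item For the stadium, the local eigenvalue process and the level spacing distribution converge to those of the GOE (Theorem \ref{thm:stadium}).
\item For the rectangle obtained by removing the round cap, the limit is Poisson (Remark \ref{rem:rect}). This is elementary, but it shows that the limit $\ell\to\infty$ does not itself create level repulsion.
\item Behind the first statement is a general criterion. Let $S$ be a symmetric unitary matrix whose entries are small on average, and such that the Markov chain $(|S_{ab}|^2)$ has no bottleneck between large sets. Then $S$ multiplied by independent random phases has GOE statistics (Theorem \ref{thm:sine}), and its scattering matrices converge to the circular orthogonal ensemble (Theorem \ref{thm:coe}).
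\end{itemize}

\begin{remark}
In its original form, the BGS conjecture concerns a fixed $\ell$ and $E_0\to\infty$. We do not prove that statement. Our theorem covers the semiclassical limits $E_0\to\infty$ in which $\ell\ge \ell_0(E_0)$, for a function $\ell_0$ that we do not estimate. The cap is fixed throughout, and the wavelength tends to zero relative to its size.
\end{remark}

\subsection{Physical background}
In the scattering approach of Doron and Smilansky \cite{DS}, a wave with wavenumber $k$ travels along the rectangle in one of $N=\lfloor k/\pi\rfloor$ transverse modes. The cap mixes these modes through a unitary matrix $S(k)$, and a round trip multiplies each mode by a phase. For barrier billiards, Bogomolny \cite{Bog} proposed to treat such phases as independent random variables. When $\ell\to\infty$, this becomes exact, for the same reason as in quantum graphs with incommensurate lengths \cite{KS,BaGa}. Random matrix statistics for the resulting ensembles were conjectured by Tanner \cite{Tan} and derived by supersymmetric methods in \cite{GA,PW}. Those derivations are not mathematical proofs; see the review \cite{BeGn}, and \cite{MO} for mesoscopic results on random quantum graphs.

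The stadium presents a further difficulty. Some modes correspond to rays that bounce almost vertically, and others to rays that creep along the arc. Geometrical optics does not describe them, so we have no information on the corresponding rows of $S(k)$. Their number is a power of $N$, whereas a perturbation of rank one already moves the eigenvalues by a mean spacing. Hence they cannot be discarded as an error term.

\medskip

The paper is structured as follows. Section \ref{sec:res} states the results and describes the proof. In Section \ref{sec:stadium}, we deduce Theorem \ref{thm:stadium} from Theorem \ref{thm:sine}, and in Section \ref{sec:sine}, we deduce Theorem \ref{thm:sine} from Theorem \ref{thm:coe}. Section \ref{sec:coe} reduces Theorem \ref{thm:coe} to three lemmas, which are proved in Sections \ref{sec:flow} and \ref{sec:prep}. The estimates on $S(k)$ are proved in Appendix \ref{sec:app}.

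\medskip
\noindent{\bf Notations.} The letters $C$ and $c$ denote positive constants that may vary between occurrences. A vector is identified with the corresponding diagonal matrix, and $\one$ is the constant vector. We write $\|\cdot\|$ for the Euclidean and operator norms, and $\bar f$ for the mean of a real vector $f$. The indices of a unitary matrix are called \emph{channels}. For a symmetric unitary matrix $S$, we set
\[
p_{ab}:=|S_{ab}|^2,\qquad P\equiv P_S:=(p_{ab}),\qquad \cE(f)\equiv\cE_S(f):=\langle f,(1-P)f\rangle=\frac12\sum_{a,b}p_{ab}(f_a-f_b)^2 .
\]
The matrix $P$ is symmetric and stochastic. We write $\Pi$ for the orthogonal projection onto the constant vectors, on whichever set of channels is under consideration. ``With high probability'' means with probability $1-\oo(1)$.

\section{Main results}\label{sec:res}

\subsection{The model and main results}
Let $\mathrm{COE}_m$ be the law of $VV^\top$, where $V$ is Haar distributed on $U(m)$. It is the only law on symmetric unitary matrices that is invariant under $U\mapsto VUV^\top$ for all $V\in U(m)$. As $m\to\infty$, its eigenphases multiplied by $m/2\pi$ converge to a stationary point process $\Sine$ of intensity one, which is also the bulk limit of the GOE \cite{Meh}. The GOE spacing distribution is given by $1-F_{\rm GOE}(s)=-\frac{\dd}{\dd s}\P(\Sine(0,s]=0)$.

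Let $E_1\le E_2\le\cdots$ be the Dirichlet eigenvalues of $-\Delta$ on $\Omega_\ell$. By Weyl's law, their mean spacing is $4\pi/|\Omega_\ell|$.

\begin{theorem}[The stadium: eigenvalues]\label{thm:stadium}
Let $E$ be uniformly distributed on $[0,E_0]$. As $\ell\to\infty$, the point process
\[
\Xi_{\ell,E_0}:=\sum_{j}\delta_{\frac{|\Omega_\ell|}{4\pi}(E_j-E)}
\]
converges in law to a point process $\Xi_{E_0}$. As $E_0\to\infty$, $\Xi_{E_0}$ converges in law to $\Sine$. Moreover, with $J:=\#\{j:E_j\le E_0\}$, we have for every $s>0$ that
\begin{equation}\label{eq:spacing}
\lim_{E_0\to\infty}\limsup_{\ell\to\infty}\left|\frac1J\,\#\Big\{j<J:\ \frac{|\Omega_\ell|}{4\pi}(E_{j+1}-E_j)\le s\Big\}-F_{\rm GOE}(s)\right|=0 .
\end{equation}
\end{theorem}

We now introduce the random phase model to which this theorem will be reduced.

\begin{assumption}\label{assm}
Let $S$ be a deterministic $N\times N$ symmetric unitary matrix, with $N\to\infty$. There are constants $C_0>0$ and $\delta\in(0,1)$ such that
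\begin{equation}\label{eq:A1}
\frac1N\sum_{a,b}p_{ab}^2\le C_0N^{-\delta},
\end{equation}
and such that for every $f\in[-1,1]^N$,
\begin{equation}\label{eq:A2}
\frac1N\sum_a(f_a-\bar f)^2\le C_0\Big(\frac{\cE(f)+1}{N}\Big)^{\delta}.
\end{equation}
The phases $\theta_1,\ldots,\theta_N$ are independent and uniform on $\R/4\pi\Z$.
\end{assumption}

If $f$ is the indicator of a set $A$, then $\cE(f)=\|S_{AA^c}\|_{\HS}^2$. So \eqref{eq:A2} is a lower bound on the Hilbert--Schmidt norm of the coupling across every large cut, in the spirit of the condition in \cite{SYY}. Neither condition controls an individual row of $S$.

Let $e^{\ii\lambda_j}$, $\lambda_j\in[0,2\pi)$, be the eigenvalues of $e^{\ii\theta}S$. For $\theta\in\R^N$, define the counting function
\begin{equation}\label{eq:count}
\cN(\theta)\equiv\cN_S(\theta):=\frac1{2\pi}\Big(\sum_x\theta_x+\arg\det S-\sum_j\lambda_j\Big)\in\Z .
\end{equation}
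Its increment along a path is the signed number of times an eigenvalue passes through $1$.

\begin{theorem}[Random phases: eigenvalues]\label{thm:sine}
Under Assumption \ref{assm}, let $\mu\in[0,\infty)^N$ be deterministic weights with $\bar\mu\to1$ and $\lim_{K\to\infty}\limsup_N N^{-1}\sum_x\mu_x\one(\mu_x>K)=0$. Then the finite-dimensional distributions of
\[
t\mapsto \cN(\theta+2\pi t\mu/N)-\cN(\theta),\qquad t\in\R,
\]
converge to those of the counting function of $\Sine$.
\end{theorem}

For a set $O$ of channels, define the scattering matrices
\begin{equation}\label{eq:SO}
S^O:=S_{OO}+S_{OO^c}\big(e^{-\ii\theta_{O^c}}-S_{O^cO^c}\big)^{-1}S_{O^cO},\qquad U^O:=e^{\ii\theta_O/2}S^Oe^{\ii\theta_O/2}.
\end{equation}
The inverse exists almost surely, since the determinant is a nonzero trigonometric polynomial. We say that the channels in $O$ are \emph{open} and the others are \emph{closed}.

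\begin{theorem}[Random phases: scattering matrices]\label{thm:coe}
Under Assumption \ref{assm}, let $\mu\in[0,C]^N$ be deterministic with $\bar\mu=1$. Fix $m\ge1$. Let $A$ consist of $m$ samples from the law $(\mu_x/N)_x$, independent of each other and of $\theta$; they are distinct with high probability. Then $U^A$ converges in law to $\mathrm{COE}_m$.
\end{theorem}

\subsection{Closing a channel}
Suppose a vector $v$ satisfies
\begin{equation}\label{eq:closed}
v_y=e^{\ii\theta_y}(Sv)_y\qquad\text{for all }y\notin O .
\end{equation}
Then $v$ is determined by $v|_O$, which is arbitrary, and $(Sv)|_O=S^Ov|_O$. It follows that $S^O$ is unitary, and that the channels may be closed one at a time in any order. It is symmetric by \eqref{eq:SO}. Closing a single channel $x$ replaces $S$ by
\begin{equation}\label{eq:step}
S'_{ab}=S_{ab}+wS_{ax}S_{xb}\quad (a,b\ne x),\qquad w:=\frac{e^{\ii\theta_x}}{1-e^{\ii\theta_x}S_{xx}} .
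\end{equation}
If $|S_{xx}|=1$, then $S'$ is a restriction of $S$. Otherwise, $\E w^j=0$ for $j\ge1$ and $\E|w|^2=(1-p_{xx})^{-1}$. Each phase is revealed only when its channel is closed, so the order may be chosen adaptively.

\begin{lemma}\label{lem:step}
Suppose $\max_yp_{xy}\le\Lambda^2\le1/4$, so that $|w|\le 2$. Let $D:=\E P_{S'}-P_{S'}$, where the expectation is over $\theta_x$. Then $D\one=0$, $D^2\le C\Lambda^2\diag(p_{xy})_{y\neq x}$, and
\[
\cE_{S'}(f)=\min_{f_x\in\R}\cE_S(f,f_x)+\langle f,Df\rangle .
\]
The minimizing $f_x$ is a convex combination of the other coordinates.
\end{lemma}

\begin{proof}
Since $\E|S'_{ab}|^2=p_{ab}+p_{ax}p_{xb}/(1-p_{xx})$, the matrix $1-\E P_{S'}$ is the Schur complement of $1-P$. This gives the identity, with minimizer $\sum_{y\ne x}p_{xy}f_y/(1-p_{xx})$. We have $D\one=0$ because $P_{S'}$ is stochastic. Finally, write $S'=S_0+wuu^\top$ with $u=(S_{yx})_{y\ne x}$ and $\|S_0\|\le1$. In $\langle g,P_{S'}f\rangle=\tr(gS'fS'^*)$, every term containing $w$ or $\bar w$ is at most $C\|gu\|\|fu\|$. Hence $\|Df\|\le C\Lambda\|fu\|$.
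\end{proof}

Suppose we reach the open set $O$ by a sequence of such steps, and extend each $D$ by zero. By induction,
\begin{equation}\label{eq:variational}
\cE_{S^O}(f)=\min_{\hat f|_O=f}\Big[\cE_S(\hat f)+\Big\langle\hat f,\Big(\sum D\Big)\hat f\Big\rangle\Big],
\end{equation}
and the minimum is attained at some $\hat f$ with $\|\hat f\|_\infty\le\|f\|_\infty$. The sum $\sum D$ is a martingale. We will use the matrix Freedman inequality \cite{Tro}. Let $Y_t$ be a martingale of $d\times d$ Hermitian matrices with $Y_0=0$. Suppose its increments have norm at most $R$, and its predictable quadratic variation has norm at most $\sigma^2$. Then
\begin{equation}\label{eq:freedman}
\P\Big(\max_t\|Y_t\|\ge u\Big)\le2d\exp\Big(-\frac{u^2/2}{\sigma^2+Ru/3}\Big).
\end{equation}

\subsection{Proof ideas}

\noindent{\bf The stadium.} As $\ell\to\infty$, the round trip phases equidistribute, which leads to the random phase model with $S=S(k)$. We verify Assumption \ref{assm} by constructing beams from Bessel functions. For steep rays, only two trajectories connect a given pair of modes, and one has a larger amplitude than the other. So interference cannot disconnect the Markov chain $P$.

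\medskip
\noindent{\bf Universality.} Suppose first that $\|P-\Pi\|$ is small. We close the channels in a random order, and show that this property persists until a bounded number remain. The identity \eqref{eq:variational} and its analysis by matrix martingales are modeled on the approximate Gaussian elimination of Kyng and Sachdeva \cite{KyS}. For the Anderson model, fourth moments of rows are used in \cite{BDH}, and they are combined with Schur elimination and Dirichlet forms in \cite{OAI1}.

The values of the scattering states at a random channel have moment tensors that can be compared with Gaussian ones. We find a norm of the difference that grows more slowly than any power of the number of channels. The states are therefore asymptotically Gaussian, which makes the limit of $U^A$ invariant under $O(m)$. Gaussian eigenvectors are also the input to eigenvalue universality in \cite{HHW}, where they are combined with the loop equations of \cite{BH}. Here we use instead that $U^A$ is exactly invariant under diagonal phases, and that these two groups generate $U(m)$.

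\medskip
\noindent{\bf Exceptional channels.} Under Assumption \ref{assm} alone, we first leave the bad channels open and close most of the others. The result is close in Hilbert--Schmidt norm to a good reference matrix. We then close, in both matrices and with the same phase, any channel whose two rows differ. An exact identity shows that this lowers their expected distance, so the process ends with all rows close. A related problem is solved in \cite{OAI1} by a different clearing procedure.

\section{The stadium: eigenvalues}\label{sec:stadium}

In this section, we prove Theorem \ref{thm:stadium}. Let $\pi N<k<\pi(N+1)$ with $N\ge1$, and set
\[
k_a:=\sqrt{k^2-\pi^2a^2}=:k\cos\alpha_a\quad(1\le a\le N),\qquad \kappa_a:=\sqrt{\pi^2a^2-k^2}\quad(a>N),
\]
with $\alpha_a\in(0,\pi/2)$. Let $\cC:=\Omega_\ell\cap\{z_1>0\}$ be the cap. We consider Dirichlet solutions of $(\Delta+k^2)v=0$ on $\Omega_\infty$ which, for $z_1<0$, have the form
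\begin{equation}\label{eq:modes}
v=\sum_{a\le N}\frac{c_ae^{\ii k_az_1}+c'_ae^{-\ii k_az_1}}{\sqrt{k_a}}\sqrt2\sin(\pi az_2)+\sum_{a>N}t_ae^{\kappa_az_1}\sqrt2\sin(\pi az_2).
\end{equation}
The next two lemmas are proved in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:scatter}
{\rm(i)} For each $c\in\C^N$, there is a unique solution of the form \eqref{eq:modes}. It satisfies $\|v\|_{H^2(\cC)}\le Ck^3\|c\|$ and $c'=S(k)c$, where $S(k)$ is symmetric, unitary and analytic in $k$.

{\rm(ii)} Let $I\subset(\pi N,\pi(N+1))$ be a compact interval, and let $\theta_a(k):=2\ell k_a+\pi$. For large $\ell$, there are unitary matrices $S_\ell(k)$, converging to $S(k)$ in $C^1(I)$, such that for $k\in I$ the multiplicity of $k^2$ as a Dirichlet eigenvalue of $\Omega_\ell$ is $\dim\ker(1-e^{\ii\theta(k)}S_\ell(k))$.
\end{lemma}

\begin{lemma}\label{lem:semi}
Let $\e=k^{-\sigma}$ for a sufficiently small absolute constant $\sigma>0$, and let $k$ be large. Define the triangle
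\[
\cT:=\big\{(\alpha,\alpha'):\ \alpha>\pi/3,\ \ 3\alpha-\pi<\alpha'<(\pi+\alpha)/3\big\}.
\]
For each $a$ with $\sqrt\e\le\alpha_a\le\pi/2-\sqrt\e$, there are numbers $F_{ba}$, $1\le b\le N$, such that
\begin{equation}\label{eq:semi}
\sum_b|S(k)_{ba}-F_{ba}|^2\le C\sqrt\e,\qquad \max_b|F_{ba}|\le k^{-1/4}.
\end{equation}
Moreover, $|F_{ba}|^2\ge c/k$ whenever $(\alpha_a,\alpha_b)$ lies in $\cT$ at distance at least $\sqrt\e$ from $\partial\cT$.
\end{lemma}

We first use these estimates to check the hypotheses of Theorem \ref{thm:sine}.

\begin{lemma}\label{lem:verify}
For large $k\notin\pi\Z$, the matrix $S(k)$ satisfies \eqref{eq:A1} and \eqref{eq:A2} with absolute constants.
\end{lemma}

\begin{proof}
An interval of length $\eta$ contains at most $k\eta/\pi+1$ of the angles $\alpha_a$. So \eqref{eq:semi} applies to all but $\OO(\sqrt\e N)$ values of $a$. For those, $\sum_bp_{ab}^2\le\max_bp_{ab}\le C\sqrt\e$, which proves \eqref{eq:A1}.

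Let $f\in[-1,1]^N$, and write $a\to b$ if $(\alpha_a,\alpha_b)\in\cT$. Only $\OO(\sqrt\e N^2)$ pairs lie within $\sqrt\e$ of $\partial\cT$. Since $|F_{ba}|^2\le2p_{ab}+2|S_{ba}-F_{ba}|^2$, Lemma \ref{lem:semi} gives
\begin{equation}\label{eq:Q}
\frac1{N^2}\sum_{a\to b}(f_a-f_b)^2\le C\eta^6,\qquad\eta:=\big(\cE(f)/N+\sqrt\e\big)^{1/6}.
\end{equation}
We claim that the left side of \eqref{eq:A2} is at most $C\eta$, which proves \eqref{eq:A2} with $\delta=\sigma/12$. We may assume that $\eta$ is small. With $\gamma_a:=\pi/2-\alpha_a$, the relation $a\to b$ means that $\gamma_a<\pi/6$ and $\gamma_a/3<\gamma_b<3\gamma_a$. Define
\begin{gather*}
I_{-2}:=\{a:\pi/9\le\gamma_a<\pi/2-3\eta\},\qquad I_{-1}:=\{a:\pi/6-\eta<\gamma_a<\pi/6\},\\
I_j:=\{a:(2/3)^{j+1}\le6\gamma_a/\pi<(2/3)^j\}\qquad\text{for }j\ge0\text{ with }(2/3)^j\ge\eta .
\end{gather*}
These $\OO(|\log\eta|)$ sets cover all but $\OO(\eta N)$ modes, and each has at least $c\eta^2N$ elements. Any two modes from consecutive sets are related by $\to$ in one of the two directions. By \eqref{eq:Q}, the mean of $(f_a-f_b)^2$ over $I_j\times I_{j+1}$ is at most $C\eta^2$. By the triangle inequality along the chain, its mean over any $I_i\times I_j$ is at most $C\eta^2|\log\eta|^2$. The claim follows.
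\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stadium}]
The variable $k=\sqrt E$ has a density that does not depend on $\ell$, and there are no eigenvalues below $\pi^2$. So for the first limit, we may condition on $k\in I$, with $I$ as in Lemma \ref{lem:scatter}.

The functions $1,k_1,\ldots,k_N$ of $k$ are linearly independent, because their branch points are distinct. Hence, for $\nu\in\Z^N\setminus\{0\}$, the function $\sum_a\nu_ak_a$ has finitely many critical points in $I$. By the Riemann--Lebesgue lemma and Weyl's criterion, $(k,\theta(k)\bmod2\pi)$ converges in law as $\ell\to\infty$ to $(k,\theta)$, where $\theta$ is uniform and independent of $k$.

Since $\theta_a'(k)\ge2\ell$, the eigenvalues of $e^{\ii\theta(k)}S_\ell(k)$ move strictly counterclockwise for large $\ell$. Let $\tilde k^2:=k^2+4\pi t/|\Omega_\ell|$. The counting function of $\Xi_{\ell,E_0}$ at $t$ is then
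\[
\cN_{S_\ell(\tilde k)}(\theta(\tilde k))-\cN_{S_\ell(k)}(\theta(k)),
\]
with $\arg\det S_\ell$ chosen continuously. As $\ell\to\infty$, we have $\tilde k\to k$ and $\theta_a(\tilde k)-\theta_a(k)\to4\pi t/k_a$. The function \eqref{eq:count} is continuous in $(S,\theta)$ wherever $1$ is not an eigenvalue. So the counting function converges in finite-dimensional distributions to
\begin{equation}\label{eq:limit}
t\mapsto\cN_{S(k)}(\theta+2\pi t\mu/N)-\cN_{S(k)}(\theta),\qquad\mu_a:=2N/k_a .
\end{equation}
This defines $\Xi_{E_0}$ and proves the first assertion.

Fix $\eta>0$, and let $k\to\infty$ with $k-\pi N\ge\eta$. Then $\mu_a\le C_\eta(N/(N+1-a))^{1/2}$ and $\bar\mu\to\frac2\pi\int_0^1(1-s^2)^{-1/2}\dd s=1$. By Lemma \ref{lem:verify} and Theorem \ref{thm:sine}, \eqref{eq:limit} converges to the counting function of $\Sine$. The excluded values of $k$ have probability $\OO(\eta)$, so $\Xi_{E_0}\to\Sine$.

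It remains to prove \eqref{eq:spacing}. Comparison with rectangles of lengths $\ell$ and $\ell+1$ gives
\[
\lim_{\ell\to\infty}J/\ell=\pi^{-1}\sum_{a\ge1}(E_0-\pi^2a^2)_+^{1/2}.
\]
Hence $E_1\to\pi^2$ and $E_J\to E_0$ as $\ell\to\infty$, and $4\pi J/(|\Omega_\ell|E_0)\to1$ in the iterated limit. Denote the rescaled gaps by $s_j$. For every $s>0$, it follows that in the iterated limit,
\[
\frac1J\sum_{j<J}(s_j-s)_+=\P\big(\Xi_{\ell,E_0}(0,s]=0\big)+\oo(1)\to\P\big(\Sine(0,s]=0\big).
\]
The left side is convex in $s$ and the limit is differentiable. So the right derivatives converge, which is \eqref{eq:spacing}.
\end{proof}

\begin{remark}\label{rem:rect}
For the $\ell\times1$ rectangle, \eqref{eq:limit} holds with $S(k)=-1$. Given $k$, it describes a superposition of $N$ independent, uniformly shifted lattices with intensities $2/k_a$. As $k\to\infty$ with $k-\pi N\ge\eta$, these intensities tend to zero uniformly and their sum tends to one. So the iterated limit is the Poisson process of intensity one.
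\end{remark}

\section{Random phases: eigenvalues}\label{sec:sine}

In this section, we deduce Theorem \ref{thm:sine} from Theorem \ref{thm:coe}. The idea is that a shift of all the phases can be replaced by a larger shift of $m$ of them. Let $v_1,\ldots,v_N$ be an orthonormal eigenbasis of $e^{\ii\theta}S$, chosen measurably. Up to its ordering, we may take it to be invariant under $\theta\mapsto\theta+u\one$.

\begin{lemma}\label{lem:average}
{\rm(i)} For $h\in\R^N$, we have $\E|\cN(\theta+h)-\cN(\theta)|\le\frac1{2\pi}\E\sum_j|\langle v_j,hv_j\rangle|$.

{\rm(ii)} Let $F$ be a bounded Borel function on $(\R/2\pi\Z)^N$ that does not depend on $\theta_x$. Then
\[
\E\sum_j|v_j(x)|^2F(\theta-\lambda_j\one)=\E F(\theta).
\]
\end{lemma}

\begin{proof}
For (i), let $\chi$ be a smooth even probability density with small support, and let $\chi^{\rm per}$ be its $2\pi$-periodization. Set $\cN_\chi(\theta):=\int\cN(\theta+u\one)\chi(u)\dd u$. First order perturbation theory gives $\partial_h\cN_\chi=\sum_j\chi^{\rm per}(\lambda_j)\langle v_j,hv_j\rangle$. We take absolute values and average over the shifts $\theta+u\one$, which bounds $\E|\partial_h\cN_\chi|$ by the right side of (i). Now integrate from $\theta$ to $\theta+h$ and let $\chi\to\delta_0$.

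For (ii), both sides are integrals of $F$ against probability measures, so it suffices to take $F=e^{\ii\nu\cdot\theta}$ with $\nu_x=0$. With $r:=\sum_y\nu_y$, the left side is $\E\big[F(\theta)((e^{\ii\theta}S)^{-r})_{xx}\big]$. The case $r=0$ is clear. If $r\ne0$, every term of this matrix entry contains a nonzero power of $e^{\ii\theta_x}$, and both sides vanish.
\end{proof}

Let $j$ be uniform on $\{1,\ldots,N\}$ and independent of $\theta$, and set $\mathcal I_x:=N|v_j(x)|^2$.

\begin{lemma}\label{lem:UI}
Under Assumption \ref{assm}, $\lim_{K\to\infty}\limsup_{N}\E\,N^{-1}\sum_x\mathcal I_x\one(\mathcal I_x>K)=0$.
\end{lemma}

\begin{proof}
Given $(\theta,j)$, choose $x$ with probability $|v_j(x)|^2$, and then choose $y\ne x$ uniformly. We need to show that $\mathcal I_x$ is tight. Let $s$ be the off-diagonal entry of $S^{\{x,y\}}$, evaluated at the phases $\theta-\lambda_j\one$. By Lemma \ref{lem:average}(ii), the pair $(x,y)$ is uniform, and given this pair, the phases on which $s$ depends are independent and uniform. By Theorem \ref{thm:coe}, $|s|$ converges in law to the modulus of the off-diagonal entry of $\mathrm{COE}_2$, so $|s|^{-1}$ is tight. The vector $v_j$ satisfies \eqref{eq:closed} at every channel with these phases. The equation at $y$ gives $|s||v_j(x)|\le2|v_j(y)|$. Thus $\mathcal I_x\le4\mathcal I_y/|s|^2$, and $\E\mathcal I_y\le2$.
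\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sine}]
The bound in Lemma \ref{lem:average}(i) is at most $\|h\|_1/2\pi$. By truncating and rescaling $\mu$, we may therefore assume that $\mu\le C$ and $\bar\mu=1$. Let $A$ be as in Theorem \ref{thm:coe}, and let $\one_A$ be its indicator, counted with multiplicity. By Lemma \ref{lem:average}(i) and translation invariance,
\begin{align*}
\E\Big|\cN\Big(\theta+\frac{2\pi t\mu}N\Big)-\cN\Big(\theta+\frac{2\pi t\one_A}m\Big)\Big|
&\le|t|\,\E\Big|\frac1N\sum_x\mu_x\mathcal I_x-\frac1m\sum_{x\in A}\mathcal I_x\Big|\\
&\le\frac{|t|K}{\sqrt m}+\frac{C|t|}N\,\E\sum_x\mathcal I_x\one(\mathcal I_x>K)
\end{align*}
for any $K>0$. By Lemma \ref{lem:UI}, this tends to zero as $N\to\infty$ and then $m\to\infty$.

By \eqref{eq:closed}, restriction to $A$ identifies $\ker(1-e^{\ii(\theta+u\one_A)}S)$ with $\ker(1-e^{\ii u}e^{\ii\theta_A}S^A)$. In particular, nonzero vectors in this kernel do not vanish on $A$, so all crossings are counterclockwise as $u$ increases. Hence $u\mapsto\cN(\theta+u\one_A)-\cN(\theta)$ is the counting function of the eigenphases of $(U^A)^*$. We conclude by applying Theorem \ref{thm:coe} and then letting $m\to\infty$.
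\end{proof}

\section{Random phases: scattering matrices}\label{sec:coe}

In this section, we prove Theorem \ref{thm:coe} using three key lemmas. The first removes the exceptional channels. Its proof is given in Section \ref{sec:prep}.

\begin{lemma}\label{lem:prep}
Under Assumption \ref{assm}, there are a constant $c_0\in(0,1)$ and a randomized adaptive rule for closing channels with the following property. With high probability, the set $G$ of channels left open satisfies
\[
\|P_{S^G}-\Pi\|\le N^{-c_0},\qquad|G\triangle O|\le N^{-c_0}|O|.
\]
Here $O$ is a uniformly random set of a deterministic size tending to infinity, independent of $\theta$.
\end{lemma}

Given the history of this procedure, the phases in $G$ are still independent and uniform. The other two lemmas are applied to $S^G$, which we rename $S$ in their statements and proofs.

\begin{definition}[Closing flow]\label{def:flow}
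Let $S$ be an $n\times n$ symmetric unitary matrix with $\|P-\Pi\|\le\rho:=n^{-c_0}$, where $n\to\infty$, and let $\mu\in[0,C]^n$. Close the channels in a uniformly random order. At \emph{stage} $M$, the open set $O_M$ has $M$ elements. Set $\Lambda_M^2:=\rho^{3/4}+M^{-1}\log^2M$. We call stage $M$ \emph{regular} if $S^{O_M}$ satisfies
\begin{equation}\label{eq:regular}
\max_{a,b}p_{ab}\le\Lambda_M^2,\qquad\|P-\Pi\|\le\rho^{1/4}+M^{-1/4},\qquad\max_a\sum_bp_{ab}^2\le C_1(\rho+M^{-1}),
\end{equation}
where $C_1$ is a large absolute constant. Let $\mathcal R_M$ be the event that the stages $n,n-1,\ldots,M$ are regular. Finally, set
\[
n_1:=\lfloor\rho^{-1/2}\rfloor,\qquad n_2:=n_1-\lfloor n_1^{1/4}\rfloor,\qquad X:=O_{n_1}\setminus O_{n_2},\qquad \hat\mu:=\frac1{n_1}\sum_{x\in O_{n_1}}\mu_x .
\]
\end{definition}

\begin{lemma}\label{lem:regular}
There are constants $M_0$ and $C$ such that $\P(\mathcal R_M)\ge1-C/M$ for large $n$ and all $M_0\le M\le n$.
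\end{lemma}

Let $U:=e^{\ii\theta/2}Se^{\ii\theta/2}$. For a fixed $M$, write $O=O_M$ and $\Phi:=(1-U_{O^cO^c})^{-1}U_{O^cO}$. The row $\Phi_x\in\C^M$ lists the values of the $M$ scattering states at the channel $x$.

\begin{lemma}\label{lem:gauss}
Fix $M\ge M_0$. Let $\mathfrak g$ be the centered Gaussian measure on $\C^M\cong\R^{2M}$ with the same second moments as $|X|^{-1}\sum_{x\in X}\delta_{\Phi_x}$. Then $\E[\one_{\mathcal R_M}\int\|z\|^2\dd\mathfrak g]$ is bounded as $n\to\infty$. Moreover, for every polynomial $Q$ on $\R^{2M}$,
\[
\one_{\mathcal R_M}\Big(\frac1{|X|}\sum_{x\in X}\mu_xQ(\Phi_x)-\hat\mu\int Q\,\dd\mathfrak g\Big)\to0\qquad\text{in probability.}
\]
\end{lemma}

These two lemmas are proved in Section \ref{sec:flow}.

\begin{proof}[Proof of Theorem \ref{thm:coe}]
Now let $A$ be a uniformly random $m$-tuple of distinct channels, and set $\mu_A:=\prod_{x\in A}\mu_x$. Up to $\oo(1)$ in total variation, the law in the theorem is $\E[\mu_A\one(U^A\in\cdot)]$. Let $\nu$ be a subsequential limit. It is invariant under $U\mapsto VUV^\top$ for diagonal unitary $V$, since $S^A$ does not depend on $\theta_A$. In particular, $1$ is $\nu$-almost surely not an eigenvalue. Every unitary matrix has the form $R_1VR_2$, with $R_1,R_2\in O(m)$ and $V$ diagonal. So it suffices to show that
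\begin{equation}\label{eq:goal}
\E\,\mu_A\big[\varphi(R\,\mathcal G R^\top)-\varphi(\mathcal G)\big]\to0,\qquad\mathcal G:=(1-U^A)^{-1},
\end{equation}
for every $R\in O(m)$ and every bounded Lipschitz function $\varphi$.

We may sample $A$ from the set $O$ of Lemma \ref{lem:prep}. At a cost of $\oo(1)$ in total variation, we may then sample it from $G$ instead. After conditioning, it suffices to prove \eqref{eq:goal} in the setting of Definition \ref{def:flow}. There we may sample $A$ from the uniformly random set $X$.

Fix a large $M$, and write $O=O_M$. The Schur complement formula gives $\mathcal G=[(1-U)^{-1}]_{AA}$ and
\begin{equation}\label{eq:split}
\mathcal G=\big(1-(U^{A\cup O})_{AA}\big)^{-1}+\Phi_A(1-U^O)^{-1}\Phi_A^\top,
\end{equation}
where $\Phi_A$ has rows $\Phi_x$, $x\in A$. The set $A\cup O$ is uniformly random and independent of $\theta$. By Lemma \ref{lem:regular} at stage $M+m$, the first term in \eqref{eq:split} is $1+\OO(m\Lambda_M)$ with probability $1-\OO(1/M)$. The matrix $(1-U^O)^{-1}$ is tight, because the law of $U^O$ is invariant under multiplication by a scalar phase.

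Now condition on $\theta$ and on the order of closing. Lemma \ref{lem:gauss} and the method of moments show that, on $\mathcal R_M$, the bounded Lipschitz distance between $|X|^{-1}\sum_{x\in X}\mu_x\delta_{\Phi_x}$ and $\hat\mu\mathfrak g$ tends to zero in probability. So with an error $\oo(1)$, we may replace $\mu_A$ by $\hat\mu^m$, and $\Phi_A$ by a matrix with independent rows of law $\mathfrak g$. The law of this matrix is invariant under left multiplication by $R$. Hence the limit superior of the modulus of \eqref{eq:goal} is $\OO(M^{-1/2}\log M)$. Letting $M\to\infty$ completes the proof.
\end{proof}

\section{Closing flow estimates}\label{sec:flow}

Throughout this section, we work under Definition \ref{def:flow}. When we study one step from stage $M$, the symbols $S_{ab}$, $p_{ab}$ and $P$ refer to $S^{O_M}$, and $\Lambda=\Lambda_M$. The channel $x$ to be closed is uniform on $O_M$, and $\E_M$ is the expectation over $x$ and $\theta_x$.

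\subsection{Proof of Lemma \ref{lem:regular}}
Set $Y_a:=\sum_bp_{ab}^2$. At stage $n$, we have $p_{ab}\le2\rho$ and $Y_a\le2\rho$, so this stage is regular. We stop the flow at the first irregular stage. Consider a step from a regular stage $M\ge M_0$.

First, by Lemma \ref{lem:step}, the increment $D$ is centered, $\|D\|\le C\Lambda^2$, and $\E_MD^2\le C\Lambda^2/M$.

Second, the increment $\delta S_{ab}:=wS_{ax}S_{xb}\one(x\ne a,b)$ is centered and satisfies
\[
|\delta S_{ab}|\le2\Lambda^2,\qquad\E_M|\delta S_{ab}|^2\le\frac4M\sqrt{Y_aY_b}\le\frac{4C_1}M(\rho+M^{-1}).
\]

Third, expanding $|S_{ab}+wS_{ax}S_{xb}|^4$ shows that for $x\ne a$, the increment of $Y_a$ is
\[
\delta Y_a=-p_{ax}^2+4\re(wS_{ax}\zeta_x)+\OO\big(p_{ax}(P^2)_{ax}+p_{ax}^2Y_x\big),\qquad\zeta_x:=\sum_{b\ne x}S_{xb}\,p_{ab}\bar S_{ab}.
\]
For $x=a$, we set $\delta Y_a:=-p_{aa}^2$. The off-diagonal part of a unitary matrix has norm at most $2$, so $\sum_x|\zeta_x|^2\le4\Lambda^4$. Therefore $\sum_x\sup_{\theta_x}|\delta Y_a|^2\le C\Lambda^6$. Moreover, $(P^3)_{aa}\le M^{-1}+\|P-\Pi\|Y_a$. For large $M_0$ and $n$, this gives
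\begin{equation}\label{eq:drift}
M\,\E_M\delta Y_a\le-Y_a+C(P^3)_{aa}+C\Lambda^2Y_a\le C/M,
\end{equation}
where $C$ does not depend on $C_1$. Once $a$ or $b$ has been closed, the corresponding increments are set to zero.

For $H$ a power of $2$, group together the steps with $H/2<M\le H$. At the start of this group, at most $H$ channels are open. We condition on the past, apply \eqref{eq:freedman} in dimension at most $H$, and take a union bound over these channels. With probability at least $1-1/H$, all partial sums within the group satisfy
\begin{gather*}
\Big\|\sum D\Big\|\le C\Lambda_H\log H,\qquad\Big|\sum(\delta Y_a-\E_M\delta Y_a)\Big|\le C\Lambda_H^3\log H,\\
\Big|\sum\delta S_{ab}\Big|\le C\sqrt{C_1(\rho+H^{-1})\log H}+C\Lambda_H^2\log H .
\end{gather*}
Fix $M_*\ge M_0$. With probability at least $1-2/M_*$, these bounds hold for every group with $H\ge M_*$. Suppose that on this event the flow reaches a stage $M\ge M_*$, and sum over the groups.

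If $\|P_S-\Pi-\sum D\|\le\eta$, then the form in \eqref{eq:variational} lies between $(1\pm\eta)\min_{s\in\R}\|\hat f-s\one\|^2$. Minimizing over $\hat f$ shows that $\|P-\Pi\|\le\eta$ at stage $M$. Using also \eqref{eq:drift}, we obtain at stage $M$ that
\begin{align*}
\|P-\Pi\|&\le C\big(\rho^{3/8}\log^2n+M^{-1/2}\log^2M\big),\\
|S_{ab}|&\le C\sqrt{C_1}\big(\rho^{1/2}\log^2n+M^{-1/2}\log^{1/2}M\big),\\
Y_a&\le2\rho+C\big(M^{-1}+\rho^{9/8}\log^2n+M^{-3/2}\log^4M\big).
\end{align*}
Choosing $C_1$, then $M_0$, then $n$ large, we see that stage $M$ is regular. So the flow does not stop at any stage $M\ge M_*$, which proves the lemma.

\subsection{Proof of Lemma \ref{lem:gauss}}
For $M\le n_1$, we have $\Lambda_M^2\le2M^{-1}\log^2M$. Let $\cH_M$ be the space of solutions of \eqref{eq:closed} with $O=O_M$, equipped with the norm $\|v|_{O_M}\|$. These spaces are nested, but their norms differ. For $y\in O_M$, define $e_y,f_y\in\cH_M$ by
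\[
e_y|_{O_M}=\delta_y,\qquad S^{O_M}\big(f_y|_{O_M}\big)=\delta_y .
\]
Both families are orthonormal bases, and $f_x^*e_y=S_{xy}$. After $x$ is closed, the new bases are
\begin{equation}\label{eq:bases}
e_y'=e_y+wS_{xy}e_x,\qquad f_y'=f_y+\bar w\bar S_{xy}f_x\qquad(y\ne x).
\end{equation}
Using $\sum_yS_{xy}e_y^*=f_x^*$ and $|1+wS_{xx}|=|w|$, we find that, as operators on $\cH_M$,
\begin{equation}\label{eq:Gamma}
\Gamma:=\sum_{y\ne x}e_y'e_y'^*=1+we_xf_x^*+\bar wf_xe_x^* .
\end{equation}

Let $\kappa$ be a symmetric $r$-linear form on $\cH_M$. For $0\le j\le r/2$ and $\mathbf y\in O_M^j$, define
\[
T_{\mathbf y}:=\kappa(e_{y_1},f_{y_1},\ldots,e_{y_j},f_{y_j},\cdot,\ldots,\cdot),\qquad W_j:=\sum_{\mathbf y}\|T_{\mathbf y}\|^2 .
\]
Here $T_{\mathbf y}$ has $l=r-2j$ free arguments and is viewed as a linear functional on $\cH_M^{\otimes l}$. We set $W_j:=0$ for $j>r/2$. For $\tau\in(0,1/2)$, define
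\[
\cW_M(\kappa):=\sum_jM^{(1-\tau)j}W_j .
\]
At later stages, $\kappa$ is restricted to the smaller spaces. The following is the key estimate.

\begin{lemma}\label{lem:tensor}
If $M_0\le M\le n_1$ and stage $M$ is regular, then
\[
\E_M\cW_{M-1}(\kappa)\le\Big(1+\frac{r\tau}{2M}+\frac{C_{r,\tau}}{M^{1+\tau/3}}\Big)\cW_M(\kappa).
\]
\end{lemma}

\begin{proof}
Let $T_{\mathbf y}+\Delta_{\mathbf y}$ be the result of replacing each $e_{y_i},f_{y_i}$ in $T_{\mathbf y}$ by $e'_{y_i},f'_{y_i}$. By \eqref{eq:Gamma}, the new value of $W_j$ is
\[
W_j'=\sum_{\mathbf y\not\ni x}(T_{\mathbf y}+\Delta_{\mathbf y})\,\Gamma^{\otimes l}\,(T_{\mathbf y}+\Delta_{\mathbf y})^*,\qquad\|\Gamma\|\le5 .
\]
Set $\widetilde W_j:=\sum_{s=1}^j\Lambda^{2s}W_{j-s}$. We split $W_j'$ into five parts, average each over $\theta_x$, and sum over $x$. We will use repeatedly that replacing a unit vector by a free argument can only increase the norm.

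\smallskip
(1) The terms $T_{\mathbf y}T_{\mathbf y}^*$ give $MW_j-\sum_{\mathbf y}d(\mathbf y)\|T_{\mathbf y}\|^2$, where $d(\mathbf y)$ is the number of distinct entries of $\mathbf y$.

\smallskip
(2) Expand $\Delta_{\mathbf y}$ by \eqref{eq:bases}. In each term, $s\ge1$ of the pairs $(e_{y_i},f_{y_i})$ are altered. An altered pair becomes $(e_x,f_{y_i})$ or $(e_{y_i},f_x)$ with a coefficient $\OO(p_{xy_i}^{1/2})$, or $(e_x,f_x)$ with a coefficient $\OO(p_{xy_i})$. In each altered pair, bound one factor $p_{xy_i}^{1/2}$ by $\Lambda$, and sum the squared norm over $y_i$. This either creates a free argument or uses $\sum_yp_{xy}=1$. We then keep one argument $e_x$ or $f_x$, make the other such arguments free, and sum over $x$. The result is at most $C\Lambda^{2s}W_{j-s}$. Hence
\begin{equation}\label{eq:Delta}
\sum_x\sup_{\theta_x}\sum_{\mathbf y}\|\Delta_{\mathbf y}\|^2\le C\widetilde W_j,
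\end{equation}
which bounds the terms $\Delta_{\mathbf y}\Gamma^{\otimes l}\Delta_{\mathbf y}^*$.

\smallskip
(3) Expand $T_{\mathbf y}(\Gamma^{\otimes l}-1)T_{\mathbf y}^*$ by \eqref{eq:Gamma}. A term with nonzero mean contains both $w$ and $\bar w$, so it is at most $C\|T_{\mathbf y}(e_x,f_x,\cdot)\|^2$. The total is at most $CW_{j+1}$.

\smallskip
(4) Each term of $T_{\mathbf y}(\Gamma^{\otimes l}-1)\Delta_{\mathbf y}^*$ is at most $C(\|T_{\mathbf y}(e_x,\cdot)\|+\|T_{\mathbf y}(f_x,\cdot)\|)\|\Delta_{\mathbf y}\|$. By Cauchy--Schwarz and \eqref{eq:Delta}, these terms and their conjugates give at most $C(W_j\widetilde W_j)^{1/2}$.

\smallskip
(5) It remains to consider $2\re T_{\mathbf y}\Delta_{\mathbf y}^*$. A term of $\Delta_{\mathbf y}$ with nonzero mean contains both $e_x$ and $f_x$. Suppose first that it has $s\ge2$ altered pairs. Move one factor $p_{xy_i}^{1/2}$ onto $T_{\mathbf y}$, and note that $\sum_{x,\mathbf y}p_{xy_i}\|T_{\mathbf y}\|^2=W_j$. Estimate the rest as in (2), but keep both $e_x$ and $f_x$. By Cauchy--Schwarz, the contribution is at most
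\[
C\big(W_j\,\Lambda^{2s-2}W_{j-s+1}\big)^{1/2}\le C(W_j\widetilde W_j)^{1/2}.
\]
If only the $i$-th pair is altered, the contribution is at most
\[
2\sum_{\mathbf y}\sum_{x\notin\mathbf y}\frac{p_{xy_i}}{1-p_{xx}}\|T_{\mathbf y}\|\,\|T_{\mathbf y[i\to x]}\|,
\]
where $\mathbf y[i\to x]$ has $x$ in place of $y_i$. Note that $x$ occurs only once in this tuple. Fix the other coordinates. Since $\|P\|=1$, the tuples in which $y_i$ occurs only once contribute at most $(2+C\Lambda^2)\sum\|T_{\mathbf y}\|^2$, summed over those same tuples. There are fewer than $j$ other values of $y_i$, and $\sum_xp_{xy_i}^2\le\Lambda^2$. So the remaining tuples contribute at most $C\Lambda W_j$.

\smallskip
Let $d_1(\mathbf y)$ be the number of entries of $\mathbf y$ that occur only once. Then $2d_1(\mathbf y)-d(\mathbf y)\le j$. Adding the five parts, we obtain
\[
M\,\E_M(W_j'-W_j)\le(j+C\Lambda)W_j+CW_{j+1}+C\widetilde W_j+C(W_j\widetilde W_j)^{1/2}.
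\]
Multiply this by $M^{(1-\tau)j}$, and use $M^{1-\tau}\Lambda^2\le C_\tau M^{-2\tau/3}$. Every term on the right other than $jW_j$ then contributes $\OO(M^{-\tau/3}\cW_M)$. The lemma follows, because
\[
(1-M^{-1})^{(1-\tau)j}(1+j/M)\le1+\tau j/M+C/M^2\qquad\text{and}\qquad j\le r/2 .\qedhere
\]
\end{proof}

We next choose the forms to which this lemma is applied. For $x\in X$, let $\phi_x(v):=e^{-\ii\theta_x/2}v_x$. With the initial matrix $S$, the antilinear map $v\mapsto\overline{Sv}$ preserves each $\cH_M$, sends $e_y$ to $f_y$, and conjugates $\phi_x$ if $x$ is closed. So at any stage $M\le n_2$,
\begin{equation}\label{eq:Phi}
\phi_x(f_y)=\overline{\phi_x(e_y)},\qquad\Phi_{xy}=e^{\ii\theta_y/2}\phi_x(e_y).
\end{equation}
On $\cH_{n_2}$, define $\mathfrak c(v,v'):=|X|^{-1}\sum_{x\in X}\phi_x(v)\phi_x(v')$, and for $r\ge1$,
\[
\kappa_r(v_1,\ldots,v_r):=\frac1{|X|}\sum_{x\in X}\mu_x\prod_{i=1}^r\phi_x(v_i)-\hat\mu\sum_{\mathfrak p}\prod_{\{i,i'\}\in\mathfrak p}\mathfrak c(v_i,v_{i'}),
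\]
where $\mathfrak p$ ranges over the pairings of $\{1,\ldots,r\}$.

\begin{lemma}\label{lem:initial}
Condition on the flow up to stage $n_1$, and suppose that this stage is regular. Then
\[
\E\cW_{n_2}(\kappa_r)\le C_rn_1^{-1/5},\qquad\E\cW_{n_2}(\mathfrak c)\le C\big(n_1^{-1/5}+n_1^{-\tau}\big).
\]
\end{lemma}

\begin{proof}
In this proof, $S$ and $P$ refer to stage $n_1$. Let $\xi_{xy}:=\sqrt{n_1}\,e^{\ii\theta_x/2}S_{xy}=\OO(\log n_1)$. Since $|X|\Lambda_{n_1}\to0$, a Neumann series shows that the basis at stage $n_2$ satisfies
\begin{equation}\label{eq:xi}
\sqrt{n_1}\,\phi_x(e_y)=\sqrt{n_1}\,e^{\ii\theta_x/2}\big[(1-S_{XX}e^{\ii\theta_X})^{-1}S_{Xy}\big]_x=\xi_{xy}+\OO\big(n_1^{-1/4}\log^2n_1\big).
\end{equation}
For $\mathbf y\in O_{n_1}^j$ and $\mathbf z\in O_{n_1}^l$, define
\[
Z_{\mathbf y,\mathbf z}:=\frac1{|X|}\sum_{x\in X}\mu_x\prod_{i\le j}|\xi_{xy_i}|^2\prod_{i\le l}\xi^{\#}_{xz_i},
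\]
where each $\xi^\#$ is $\xi$ or $\bar\xi$. Let $\E'$ also include the uniform average over $\mathbf y$ and $\mathbf z$. We claim that
\begin{equation}\label{eq:Z}
\E'\big|Z_{\mathbf y,\mathbf z}-\hat\mu\one(l=0)\big|^2\le n_1^{-1/4}\log^Cn_1 .
\end{equation}
If $l\ge1$, this follows by averaging over $z_1$ alone, because the rows of $S$ are orthonormal. If $l=0$, we replace the average over the uniform sample $X$ by the average over $O_{n_1}$, at a mean square cost of $|X|^{-1}\log^Cn_1$. For any $h$, we have $n_1^{-1}\sum_xh_x|\xi_{xy}|^2=(Ph)_y$. By \eqref{eq:regular}, this differs from $\bar h$ by at most $2n_1^{-1/4}\|h\|_\infty$ in root mean square over $y$. Removing the factors $|\xi_{xy_i}|^2$ one at a time proves \eqref{eq:Z}. The same bound holds with $\mu$ and $\hat\mu$ replaced by $1$.

Now $n_1^jW_j$ is at most the mean square, over indices in $O_{n_2}$, of
\[
n_1^{r/2}\kappa(e_{y_1},f_{y_1},\ldots,e_{y_j},f_{y_j},e_{z_1},\ldots,e_{z_l}).
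\]
Take $\kappa=\kappa_r$, and use \eqref{eq:xi} and \eqref{eq:Z}. Up to errors of the size in \eqref{eq:Z}, the first term gives $\hat\mu\one(l=0)$. In the second term, each factor $n_1\mathfrak c$ is $\OO(\log^2n_1)$. Up to such errors, it equals $1$ on a pair $(e_{y_i},f_{y_i})$, and $0$ on any other pair. So the second term also gives $\hat\mu\one(l=0)$, and $\E\,n_1^jW_j\le Cn_1^{-1/5}$. For $\kappa=\mathfrak c$, the same estimates give $\E W_0\le Cn_1^{-1/5}$ and $\E\,n_1W_1\le C$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gauss}]
The errors in Lemma \ref{lem:tensor} are summable. Iterating that lemma gives
\[
\E\big[\one_{\mathcal R_M}\cW_M(\kappa)\big]\le C_{r,\tau}\,n_1^{r\tau/2}\,\E\big[\one_{\mathcal R_{n_1}}\cW_{n_2}(\kappa)\big].
\]
By Lemma \ref{lem:initial}, the right side is bounded for $\kappa=\mathfrak c$ and $\tau=1/5$. Since $\int\|z\|^2\dd\mathfrak g=\sum_y\mathfrak c(e_y,f_y)$, this proves the first assertion. For $\kappa=\kappa_r$ and $\tau=1/(5r)$, the right side is $\OO(n_1^{-1/10})$. If $Q$ is a monomial of degree $r\ge1$ in $z$ and $\bar z$, then by \eqref{eq:Phi} and Wick's formula, the difference in the lemma is a value of $\kappa_r$ on unit vectors of $\cH_M$. So its modulus is at most $\cW_M(\kappa_r)^{1/2}$. The case $Q=1$ is the law of large numbers.
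\end{proof}

\section{Exceptional channels}\label{sec:prep}

This section is devoted to the proof of Lemma \ref{lem:prep}. We will use the following fact. Suppose $S$ and $T$ are square matrices with $\|(|T_{ab}|^2)\|\le1$, and let $0<\eta\le1$. Then
\begin{equation}\label{eq:perturb}
\big\|(|S_{ab}-T_{ab}|^2)\big\|\le\eta\quad\Longrightarrow\quad\big\|(|S_{ab}|^2-|T_{ab}|^2)\big\|\le3\sqrt\eta .
\end{equation}
This follows from the entrywise bound $\big||s|^2-|t|^2\big|\le\sqrt\eta|t|^2+(1+\eta^{-1/2})|s-t|^2$. For symmetric matrices, the hypothesis holds if each row of $S-T$ has squared norm at most $\eta$.

\medskip
\noindent{\bf Step 1: Closing the flat channels.}
Let $\Lambda:=N^{-\delta/8}$ and $q:=\lceil N^{1-c_1}\rceil/N$, where $c_1>0$ is small in terms of $\delta$. We draw channels in a uniformly random order until $qN$ remain, and call the remaining set $O$. A drawn channel $x$ is closed if the current matrix satisfies $\max_yp_{xy}\le\Lambda^2$. Otherwise, it is left open. Let $O^+\supset O$ be the final open set.

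Let $\Sigma:=\sum_{a,b}p_{ab}^2$ for the current matrix. By \eqref{eq:step}, closing $x$ increases its expectation by at most $C(P^3)_{xx}+C(P^2)_{xx}^2$. The sum of this bound over $x$ is at most $C\Sigma$. So when $M$ channels are undrawn, \eqref{eq:A1} gives $\E\Sigma\le C(N/M)^CN^{1-\delta}$. The next channel is left open with probability at most $\E\Sigma/(M\Lambda^4)$. Hence
\[
\E|O^+\setminus O|\le Cq^{-C}N^{1-\delta/2}.
\]
Next, by Lemma \ref{lem:step}, the quadratic variation of $\sum D$ is at most $C\Lambda^2\log N$.

In the rest of this step, $p$ and $\cE$ refer to the original matrix. By \eqref{eq:A1}, we have
\[
\E\sum_y\Big|\sum_{x\in O}p_{xy}-q\Big|\le\sum_y\Big(\sum_xp_{xy}^2\Big)^{1/2}\le CN^{1-\delta/2}.
\]
Let $\pi_y:=\sum_{x\in O^+}p_{xy}$. By Markov's inequality and \eqref{eq:freedman}, for small $c_1$ we have with high probability that
\begin{equation}\label{eq:three}
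|O^+\setminus O|+\sum_y|\pi_y-q|+N\Big\|\sum D\Big\|\le q^2N .
\end{equation}
On this event, $\sum_{x,y\in O^+}p_{xy}\le Cq^2N$.

Let $f\in[-1,1]^{O^+}$, and let $\hat f$ minimize $\cE$ among its extensions with values in $[-1,1]$. By \eqref{eq:variational} and \eqref{eq:three}, $\cE_{S^{O^+}}(f)=\cE(\hat f)+\OO(q^2N)$. Extending $f$ by the constant $\bar f$ shows that
\[
\cE(\hat f)\le\|f-\bar f\|^2+Cq^2N\le CqN .
\]
Let $s$ be the mean of $\hat f$. Then \eqref{eq:A2} gives $\sum_y|\hat f_y-s|\le Cq^{\delta/2}N$. Therefore, by \eqref{eq:three},
\[
\cE(\hat f)\ge\sum_{x\in O^+,\,y\notin O^+}p_{xy}(f_x-\hat f_y)^2\ge\|f-s\|^2-4\sum_y\pi_y|\hat f_y-s|-Cq^2N\ge\|f-\bar f\|^2-Cq^{1+\delta/2}N .
\]
Write $S^+:=S^{O^+}$, $P^+:=P_{S^+}$ and $n_+:=|O^+|$. Combining the two bounds and polarizing, we obtain
\begin{equation}\label{eq:cut}
|\langle f,(P^+-\Pi)g\rangle|\le\e n_+\|f\|_\infty\|g\|_\infty,\qquad\e:=Cq^{\delta/2}.
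\end{equation}
From now on, we condition on an outcome for which this holds.

\medskip
\noindent{\bf Step 2: A reference matrix.}
By Grothendieck's factorization theorem \cite{Pis}, \eqref{eq:cut} implies that there is a probability vector $\omega$ such that
\[
|\langle f,(P^+-\Pi)g\rangle|\le C\e n_+\|f\|_{L^2(\omega)}\|g\|_{L^2(\omega)}\qquad\text{for all }f,g .
\]
Let $Z_1:=\{x:\omega_x>\e^{-1/2}/n_+\}$. Then $|Z_1|\le\e^{1/2}n_+$, and the restriction of $P^+-\Pi$ to the complement of $Z_1$ has norm at most $C\e^{1/2}$.

Starting from $Z=Z_1$, we repeatedly add to $Z$ any channel $a$ with $\sum_{z\in Z}P^+_{az}>\e^{1/8}$. After $i$ additions,
\[
\e^{1/8}i\le|Z_1|+\big(i/n_++C\e^{1/2}\big)i .
\]
This fails for $i=\lceil2\e^{3/8}n_+\rceil$. So the process ends with $|Z|\le3\e^{3/8}n_+$.

Let $G_0:=O^+\setminus Z$ and $n:=|G_0|$. Take the Takagi factorization $S^+_{G_0G_0}=V\diag(s_j)V^\top$, with $V$ unitary and $0\le s_j\le1$. Define the symmetric unitary matrix $T:=VV^\top$. The $a$-th row of $T-S^+_{G_0G_0}$ has squared norm
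\[
\sum_j|V_{aj}|^2(1-s_j)^2\le\sum_j|V_{aj}|^2(1-s_j^2)=\sum_{z\in Z}P^+_{az}\le\e^{1/8}.
\]
We now close all channels in $Z$. The matrix $S^{G_0}-S^+_{G_0G_0}$ has rank at most $|Z|$ and norm at most $2$. Using \eqref{eq:perturb}, we get
\begin{equation}\label{eq:reference}
\|P_T-\Pi\|\le\eta:=C\e^{1/16},\qquad\|S^{G_0}-T\|_{\HS}^2\le C|Z|\le C\e^{3/8}n .
\end{equation}

\medskip
\noindent{\bf Step 3: Coupled closing.}
We evolve the pair $(S,T)$, starting from $(S^{G_0},T)$. Before each step, we replace $T$ by $e^{\ii\beta}Te^{\ii\beta}$, where the real vector $\beta$ minimizes the Hilbert--Schmidt distance to $S$. This does not change $P_T$. At the minimum, the numbers
\[
h_x:=1-\sum_b\bar T_{xb}S_{xb}
\]
are real. So $2h_x$ is the squared distance between the $x$-th rows, and $\frac12\|S-T\|_{\HS}^2=\sum_xh_x$. If $h_x>\e^{1/16}$ for some $x$, we close one such $x$ in both matrices with the phase $\theta_x$. We stop when there is no such $x$, when $\lfloor\eta^2n\rfloor$ channels have been closed, or when $\max_x|T_{xx}|>1/2$.

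Consider one step, and let $u:=\bar T_{xx}S_{xx}$ and $g:=\sum_{b\ne x}\bar T_{xb}S_{xb}=1-u-h_x$. The two factors $w$ in \eqref{eq:step} satisfy $\E\bar w_Tw_S=(1-u)^{-1}$. Hence the expected change of $\frac12\|S-T\|^2_{\HS}$ is
\begin{equation}\label{eq:heal}
\re\Big(-1+2g+u-\frac{g^2}{1-u}\Big)=-h_x^2\re\frac1{1-u}\le-\frac{h_x^2}2 .
\end{equation}
This also holds when $|S_{xx}|=1$, since then $g=0$. By \eqref{eq:reference} and \eqref{eq:heal}, the expected number of steps is at most $C\e^{1/4}n=\oo(\eta^2n)$. So with high probability, the second stopping condition is not met.

\medskip
\noindent{\bf Step 4: Stability of the reference.}
Let $T^t$ be the reference after $t$ steps, with the phases $\beta$ undone. It is obtained from $T^0$ by closing adaptively chosen channels $x_0,\ldots,x_{t-1}$ with conditionally uniform phases. Let
\[
V^t_{ab}:=\sum_{s<t}|T^s_{ax_s}|^2|T^s_{x_sb}|^2,\qquad\mathsf L:=\log^2n .
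\]
The entry $T_{ab}^t$ is a martingale, and its increments have the predictable bound $2|T^s_{ax_s}||T^s_{x_sb}|$. We apply Azuma's inequality up to each dyadic level of $V_{ab}^t$ between $n^{-10}$ and $2n$. With high probability, for all $t$ and all open $a,b$,
\begin{equation}\label{eq:azuma}
|T^t_{ab}-T^0_{ab}|^2\le\mathsf L\big(V^t_{ab}+n^{-10}\big).
\end{equation}
Then $|T^t_{ab}|^2\le Q_{ab}+2\mathsf LV^t_{ab}$, where $Q_{ab}:=2|T^0_{ab}|^2+2\mathsf Ln^{-10}$. Let $A_t:=\{x_0,\ldots,x_{t-1}\}$, and define
\[
R^t:=\sum_{j\ge0}(2\mathsf L)^jQ(\one_{A_t}Q)^j .
\]
By \eqref{eq:reference} and $|A_t|\le\eta^2n$, we have $\|Q\one_{A_t}\|\le5\eta$. So the series converges, and $\|R^t-Q\|\le C\mathsf L\eta^2$.

The entry $R^t_{ab}$ is a sum over the paths from $a$ to $b$ with interior points in $A_t$. Keeping only the paths that visit $x_t$ at most once gives
\[
R^{t+1}_{ab}\ge R^t_{ab}+2\mathsf LR^t_{ax_t}R^t_{x_tb}.
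\]
By induction on $t$, it follows that $|T^t_{ab}|^2\le Q_{ab}+2\mathsf LV^t_{ab}\le R^t_{ab}$. Together with \eqref{eq:azuma}, this yields
\begin{equation}\label{eq:stable}
\big\|(|T^t_{ab}-T^0_{ab}|^2)\big\|\le C\mathsf L\eta^2 .
\end{equation}
In particular, the third stopping condition is not met either.

So with high probability, the process ends with an open set $G$ on which $\max_xh_x\le\e^{1/16}$. Applying \eqref{eq:perturb} twice, with \eqref{eq:stable} and \eqref{eq:reference}, we obtain $\|P_{S^G}-\Pi\|\le C\e^{1/32}$. Finally, $|G\triangle O|\le q^2N+|Z|+\eta^2n\le C\e^{1/8}|O|$. This completes the proof of Lemma \ref{lem:prep}.

\appendix

\section{Deterministic estimates for the cap}\label{sec:app}

\subsection{Proof of Lemma \ref{lem:scatter}}
Let $v$ be a solution of the form \eqref{eq:modes}. Since $\Omega_\infty$ is convex, $v$ is locally in $H^2$ up to the boundary. Conservation of flux gives $\|c'\|=\|c\|$. We use Rellich identities, as in \cite{CM}. For a function $\omega(z_1)$,
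\[
\operatorname{div}\Big[2\re(\omega\,\partial_1\bar v\,\nabla v)-\big(\omega(|\nabla v|^2-k^2|v|^2),0\big)\Big]=\omega'\big(2|\partial_1v|^2-|\nabla v|^2+k^2|v|^2\big).
\]
Integrating over $\cC$ with $\omega=1$ gives
\[
\int_{\rm arc}z_1|\partial_nv|^2=\int_{z_1=0}\big(|\partial_1v|^2-|\partial_2v|^2+k^2|v|^2\big)=2\sum_{a\le N}k_a\big(|c_a|^2+|c_a'|^2\big)\le4k\|c\|^2 .
\]
With $\omega=z_1$, we get
\[
2\int_\cC|\partial_1v|^2-\int_\cC\big(|\nabla v|^2-k^2|v|^2\big)=\int_{\rm arc}z_1^2|\partial_nv|^2\le4k\|c\|^2 .
\]
By Green's formula, the second integral on the left is $-\sum_{a>N}\kappa_a|t_a|^2+\OO(\|c\|^2)$. Hence
\[
\int_\cC|\partial_1v|^2+\sum_{a>N}\kappa_a|t_a|^2\le Ck\|c\|^2 .
\]
By \eqref{eq:modes}, the same bound holds for $\int_{z_1>-2}|\partial_1v|^2$. Since $v$ vanishes on the arc, it also holds for $\int_{z_1>-2}|v|^2$. Elliptic regularity now gives the $H^2$ bound, and in particular uniqueness.

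For existence, consider the functions in $H^1(\cC)$ that vanish on the arc and on $\{z_2=0\}$. Write $v_a$ for the sine coefficients of the trace on $\{z_1=0\}$. The problem is equivalent to requiring, for all such functions $u$, that
\begin{equation}\label{eq:weak}
\int_\cC(\nabla v\cdot\nabla u-k^2vu)+\sum_{a>N}\kappa_av_au_a-\ii\sum_{a\le N}k_av_au_a=-2\ii\sum_{a\le N}\sqrt{k_a}\,c_au_a,
\end{equation}
and then $c_a'=\sqrt{k_a}v_a-c_a$. The left side is a compact perturbation of a coercive form, so uniqueness implies invertibility. This form is symmetric and analytic in $k$, and hence so is $S(k)$. This proves (i).

For (ii), replace $\kappa_a$ in \eqref{eq:weak} by $\kappa_a\coth(\kappa_a\ell)$. This imposes the Dirichlet condition at $z_1=-\ell$ on the modes $a>N$. It changes the form by $\OO(e^{-c_I\ell})$ in a complex neighborhood of $I$. So for large $\ell$, the new problem is uniquely solvable and defines matrices $S_\ell(k)\to S(k)$ in $C^1(I)$. They are unitary by conservation of flux. The Dirichlet condition for the modes $a\le N$ reads $c_a=-e^{2\ii\ell k_a}c_a'$, that is, $c=e^{\ii\theta(k)}S_\ell(k)c$. This proves (ii).

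\subsection{Proof of Lemma \ref{lem:semi}}
Fix $a$ as in the lemma, and let $\alpha=\alpha_a$. We work in the half disk $\{|z|<1,\ z_1>0\}$, and antisymmetrize in $z_2$ at the end. A quantity is \emph{negligible} if it is $\OO(k^{-A})$ for every $A$, together with its derivatives. All exponents in bounds of the form $\e^{-C}$ are absolute, and $\sigma$ is chosen small in terms of them.

\medskip
\noindent{\bf Rays.} Let $\mathbf e_\beta:=(\cos\beta,\sin\beta)$. A ray with direction $\mathbf e_\beta$ and angular momentum $L=\cos\psi$, $\psi\in(0,\pi)$, lies on the line $z_1\sin\beta-z_2\cos\beta=L$. Reflection in the unit circle preserves $L$. If the initial direction is $\alpha$, then the $j$-th chord has direction $\beta_j$ and runs from $\mathbf e_{\vartheta_j}$ to $\mathbf e_{\vartheta_{j+1}}$, where
\[
\beta_j=\alpha+2j\psi,\qquad\vartheta_j=\alpha-\pi/2+(2j-1)\psi,\qquad j\ge0 .
\]
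The ray enters the half disk through the diameter if and only if $\cos\vartheta_0<0<\cos\vartheta_1$, that is, $|L|<\cos\alpha$. It leaves after $n$ reflections if $\cos\vartheta_j>0$ for $1\le j\le n$ and $\cos\vartheta_{n+1}<0$.

Let $\zeta:\R\to[0,1]$ be smooth, with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. For $n\ge1$, define
\[
\chi_n(L):=\zeta\Big(\frac{\sin\psi}\e\Big)\,\zeta\Big(\frac{-\cos\vartheta_0}{\e^2}\Big)\,\zeta\Big(\frac{-\cos\vartheta_{n+1}}{\e^2}\Big)\prod_{j=1}^n\zeta\Big(\frac{\cos\vartheta_j}{\e^2}\Big),\qquad\chi:=\sum_n\chi_n .
\]
The $\chi_n$ have disjoint supports. They vanish unless $n\le C/\e$, because the points $\mathbf e_{\vartheta_j}$ rotate by a fixed angle of size between $2\e$ and $\pi$. Each derivative of $\chi_n$ costs a factor $\e^{-C}$. For each $j$, the set of $\psi$ with $|\cos\vartheta_j|\le2\e^2$ has measure $\OO(\e^2)$. Hence
\begin{equation}\label{eq:chi}
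\chi=1\ \text{ on }(-\cos\alpha,\cos\alpha),\text{ outside a set of measure }\OO(\e).
\end{equation}
For $L\in\operatorname{supp}\chi_n$, the endpoints of all chords satisfy $|z_1|\ge\e^2$. This has two consequences.
\begin{itemize}
\item[(G1)] For $0<j<n$, the $j$-th line is at distance at least $c\e^4$ from the diameter. Indeed, a point of the disk within distance $d$ of this line is within $\OO(\sqrt d)$ of the chord.
\item[(G2)] We have $\cos\beta_0\ge\e^2$ and $\cos\beta_n\le-\e^2$. By the intersecting chords theorem, the lines $j=0$ and $j=n$ meet $\{z_1=0\}$ at points with $1-z_2^2\ge\e^4$.
\end{itemize}

\medskip
\noindent{\bf Beams.} Let $\Psi(L):=\sin\psi-\psi\cos\psi$, so that $\Psi'(L)=-\psi$ and $\Psi''(L)=1/\sin\psi$. For integers $m=kL$ with $\sin\psi\ge\e$, Debye's expansion \cite{Olv} states that for every fixed $A$,
\begin{equation}\label{eq:debye}
H_m^{(1)}(k)=\overline{H_m^{(2)}(k)}=\sqrt{\frac2{\pi k\sin\psi}}\,e^{\ii k\Psi(L)-\ii\pi/4}\Big[1+\sum_{j=1}^{A-1}\frac{Q_j(L)}{(k\sin^3\psi)^j}+\OO\big((k\e^3)^{-A}\big)\Big],
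\end{equation}
where the $Q_j$ are polynomials. So the unimodular number $r_m:=-H_m^{(1)}(k)/H_m^{(2)}(k)$ equals $\ii e^{2\ii k\Psi(L)}$ times a smooth amplitude $1+\OO(k^{-1}\e^{-3})$, up to an error of any prescribed order. For $0\le j\le n$, define
\[
g_{n,j}(\beta):=\sum_{m\in\Z}\chi_n(m/k)\,r_m^j\,e^{\ii m(\beta-\alpha)},\qquad u_{n,j}(z):=\frac1{2\pi}\int_0^{2\pi}g_{n,j}(\beta)e^{\ii kz\cdot\mathbf e_\beta}\dd\beta,\qquad u:=\sum_{n}\sum_{j=0}^nu_{n,j}.
\]
Then $(\Delta+k^2)u=0$ on $\R^2$.

By \eqref{eq:debye} and Poisson summation, $g_{n,j}$ and $u_{n,j}$ are oscillatory integrals with large parameter $k$ and with phases
\[
L(\beta-\alpha+2\pi\nu)+2j\Psi(L)\qquad\text{and}\qquad L(\beta-\alpha+2\pi\nu)+2j\Psi(L)+z\cdot\mathbf e_\beta,\qquad\nu\in\Z .
\]
The derivative in $L$ is $\beta-\beta_j+2\pi\nu$. The derivative of the second phase in $\beta$ is $L-z_1\sin\beta+z_2\cos\beta$. Wherever the gradient is at least $\e^C$, each integration by parts gains a factor $k^{-1}\e^{-C}\le k^{-1/2}$. Thus $g_{n,j}$ is negligible at distance $\e^C$ from the directions $\beta_j$, and $u_{n,j}$ is negligible at distance $\e^C$ from the corresponding lines, for $|z|\le\e^{-C}$.

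\medskip
\noindent{\bf Boundary values.} We have $2J_m(k)=H_m^{(2)}(k)(1-r_m)$. By the Jacobi--Anger expansion, the sum over $j$ therefore telescopes on the unit circle:
\[
\sum_{j=0}^nu_{n,j}(\mathbf e_\vartheta)=\frac12\sum_m\chi_n(m/k)\,\ii^me^{\ii m(\vartheta-\alpha)}\Big[H_m^{(2)}(k)+r_m^nH_m^{(1)}(k)\Big].
\]
The two phases are stationary only for $\vartheta\equiv\vartheta_0$ and $\vartheta\equiv\vartheta_{n+1}$ modulo $2\pi$. Hence $u$ is negligible on the semicircle $\cos\vartheta\ge0$.

On the diameter, the terms with $0<j<n$ are negligible by (G1). Define
\[
g^{\rm in}(\beta):=\zeta(4\e^{-2}\cos\beta)\sum_ng_{n,0}(\beta),\qquad g^{\rm out}(\beta):=\zeta(-4\e^{-2}\cos\beta)\sum_ng_{n,n}(\beta).
\]
By (G2), these cutoffs have a negligible effect. Consider the two waves generated by $g^{\rm in}$ and $g^{\rm out}$ on the line $z_1=0$. They are negligible for $1\le|z_2|\le\e^{-3}$ by (G2). For larger $|z_2|$, integration by parts in $\beta$ bounds them and their derivatives by $C_A(k|z_2|)^{-A}$. Up to negligible errors, their Fourier coefficients on $[-1,1]$ are therefore samples of their Fourier transforms. Setting $\alpha_{b}=\arcsin(\pi b/k)$ and $k_b=k\cos\alpha_b$ for all $|b|\le N$, we obtain on the diameter, up to negligible errors,
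\[
u=\sum_{|b|\le N}\frac{g^{\rm in}(\alpha_b)+g^{\rm out}(\pi-\alpha_b)}{2k_b}e^{\ii\pi bz_2},\qquad\partial_1u=\ii\sum_{|b|\le N}\frac{g^{\rm in}(\alpha_b)-g^{\rm out}(\pi-\alpha_b)}2e^{\ii\pi bz_2}.
\]
So the function $\tilde u(z):=[u(z_1,z_2)-u(z_1,-z_2)]/(\ii\sqrt{2k_a})$ has, up to negligible errors, the Cauchy data of \eqref{eq:modes} with all $t_b=0$, and with incoming and outgoing amplitudes
\begin{equation}\label{eq:cF}
c_b:=\frac{g^{\rm in}(\alpha_b)-g^{\rm in}(-\alpha_b)}{2\sqrt{k_ak_b}},\qquad F_{ba}:=\frac{g^{\rm out}(\pi-\alpha_b)-g^{\rm out}(\pi+\alpha_b)}{2\sqrt{k_ak_b}} .
\end{equation}
Apply Green's formula on $\cC$ to $\tilde u$ and $\bar v$, where $v$ is the exact solution with a unit incoming vector $d$. By the $H^2$ bound of Lemma \ref{lem:scatter}, $\langle d,c\rangle-\langle Sd,F_{\cdot a}\rangle$ is negligible, uniformly in $d$. Since $S$ is unitary,
\begin{equation}\label{eq:match}
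\|S(k)c-F_{\cdot a}\|\ \text{ is negligible.}
\end{equation}

\medskip
\noindent{\bf The incoming vector.} For $|\beta|\le\pi/2$, we have $g^{\rm in}(\beta)=k\int\chi(L)e^{\ii kL(\beta-\alpha)}\dd L$ up to a negligible error. So $c_b$ is negligible unless $|b-a|\le\e^{-C}$, and $g^{\rm in}(-\alpha_b)$ is always negligible. In that range, $k(\alpha_b-\alpha)\cos\alpha=\pi(b-a)+\OO(\e^{-C}/k)$, and hence
\[
c_b=\frac12\int_{-1}^1\chi(s\cos\alpha)e^{\ii\pi(b-a)s}\dd s+\OO(\e^{-C}/k).
\]
By Parseval's identity and \eqref{eq:chi}, $\|c-\delta_a\|^2\le C\e/\cos\alpha\le C\sqrt\e$. With \eqref{eq:match}, this proves the first bound in \eqref{eq:semi}.

\medskip
\noindent{\bf The outgoing vector.} The phase of $g_{n,n}$ has second derivative $2n/\sin\psi\ge2$. Stationary phase gives
\begin{equation}\label{eq:stationary}
g^{\rm out}(\beta)=\sum_{(n,\psi):\ \alpha+2n\psi\equiv\beta\ (2\pi)}\chi_n(\cos\psi)\sqrt{\frac{\pi k\sin\psi}n}\;\ii^ne^{2\ii nk\sin\psi+\ii\pi/4}+\OO\big(\e^{-C}k^{-1/2}\big).
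\end{equation}
Since $F_{ba}=0$ unless $k_b\ge k\e^2/4$, we get $|F_{ba}|\le\e^{-C}k^{-1/2}\le k^{-1/4}$. This is the second bound in \eqref{eq:semi}.

Finally, suppose that $\alpha>\pi/3$, and let $\psi_*:=(2\pi-\alpha)/3$. The entering rays have $\alpha<\psi<\pi-\alpha$. In this range, $\cos\vartheta_2=\sin(\alpha+3\psi)$ is negative for $\psi<\psi_*$ and positive for $\psi>\psi_*$. In the latter case, $\cos\vartheta_3=\sin(\alpha+5\psi)\le-c\cos\alpha$. So there are exactly two families of rays:
\begin{itemize}
\item For $\alpha<\psi<\psi_*$, we have $n=1$, and $\beta_1-\pi$ increases from $3\alpha-\pi$ to $(\pi+\alpha)/3$.
\item For $\psi_*<\psi<\pi-\alpha$, we have $n=2$, and $\beta_2-3\pi$ increases from $-(\pi+\alpha)/3$ to $-(3\alpha-\pi)$.
\end{itemize}
Let $(\alpha,\alpha_b)\in\cT$ be at distance at least $\sqrt\e$ from $\partial\cT$. For $\beta=\pi+\alpha_b$, the sum \eqref{eq:stationary} has a single term. It has $n=1$, $\chi_1=1$, and $\sin\psi=\cos\frac{\alpha-\alpha_b}2\ge\frac{\sqrt3}2$. For $\beta=\pi-\alpha_b$, the sum also has a single term, with $n=2$. By \eqref{eq:cF},
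\[
|F_{ba}|\ge\frac{\sqrt{\pi k}}{2k}\Big[\Big(\frac{\sqrt3}2\Big)^{1/2}-\Big(\frac12\Big)^{1/2}-\oo(1)\Big]\ge\frac c{\sqrt k}.
\]
This completes the proof of Lemma \ref{lem:semi}.

\begin{thebibliography}{99}
\bibitem{BaGa} F. Barra and P. Gaspard, \emph{On the level spacing distribution in quantum graphs}, J. Stat. Phys. 101 (2000).
\bibitem{BeGn} G. Berkolaiko and S. Gnutzmann, \emph{Quantum graph models of quantum chaos: an introduction and some recent applications}, arXiv:2604.12690.
\bibitem{BT} M. V. Berry and M. Tabor, \emph{Level clustering in the regular spectrum}, Proc. R. Soc. Lond. A 356 (1977).
\bibitem{BDH} A. Black, R. Drogin and F. Hern\'andez, \emph{Self-consistent equations and quantum diffusion for the Anderson model}, preprint (2025).
\bibitem{Bog} E. Bogomolny, \emph{Barrier billiard and random matrices}, J. Phys. A 55 (2022).
\bibitem{BGS} O. Bohigas, M.-J. Giannoni and C. Schmit, \emph{Characterization of chaotic quantum spectra and universality of level fluctuation laws}, Phys. Rev. Lett. 52 (1984).
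\bibitem{BH} P. Bourgade and J. Huang, \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617.
\bibitem{Bun} L. A. Bunimovich, \emph{On the ergodic properties of nowhere dispersing billiards}, Comm. Math. Phys. 65 (1979).
\bibitem{CVG} G. Casati, F. Valz-Gris and I. Guarneri, \emph{On the connection between quantization of nonintegrable systems and statistical theory of spectra}, Lett. Nuovo Cimento 28 (1980).
\bibitem{CM} S. N. Chandler-Wilde and P. Monk, \emph{Existence, uniqueness, and variational methods for scattering by unbounded rough surfaces}, SIAM J. Math. Anal. 37 (2005).
\bibitem{DS} E. Doron and U. Smilansky, \emph{Semiclassical quantization of chaotic billiards: a scattering theory approach}, Nonlinearity 5 (1992).
\bibitem{Dro} R. Drogin, \emph{Localization of one-dimensional random band matrices}, arXiv:2508.05802.
\bibitem{FZ} J. Fan and G. Zou, \emph{Poisson statistics of one-dimensional random band matrices}, arXiv:2609.23389.
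\bibitem{GL} P. G\'erard and \'E. Leichtnam, \emph{Ergodic properties of eigenfunctions for the Dirichlet problem}, Duke Math. J. 71 (1993).
\bibitem{GR} P. Ghosal and G. Remy, \emph{Quantum unique ergodicity and the critical crossover for 1-d Gaussian band matrices}, arXiv:2611.15085.
\bibitem{GA} S. Gnutzmann and A. Altland, \emph{Universal spectral statistics in quantum graphs}, Phys. Rev. Lett. 93 (2004).
\bibitem{Has} A. Hassell, \emph{Ergodic billiards that are not quantum unique ergodic}, Ann. of Math. 171 (2010).
\bibitem{HHW} Y. He, J. Huang and X. Wang, \emph{Bulk universality of random regular graphs}, arXiv:2610.08127.
\bibitem{KS} T. Kottos and U. Smilansky, \emph{Quantum chaos on graphs}, Phys. Rev. Lett. 79 (1997).
\bibitem{KyS} R. Kyng and S. Sachdeva, \emph{Approximate Gaussian elimination for Laplacians: fast, sparse, and simple}, Proc. FOCS (2016).
\bibitem{MO} A. Maltsev and M. Osman, \emph{Mesoscopic linear statistics for two ensembles of random generalised quantum graphs}, arXiv:2607.02356.
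\bibitem{MK} S. W. McDonald and A. N. Kaufman, \emph{Spectrum and eigenfunctions for a Hamiltonian with stochastic trajectories}, Phys. Rev. Lett. 42 (1979).
\bibitem{Meh} M. L. Mehta, \emph{Random Matrices}, third edition, Elsevier, 2004.
\bibitem{Moy} J. Moy, \emph{Smooth spectral statistics of random perturbations of Schr\"odinger operators near Anosov energy levels}, arXiv:2610.09869.
\bibitem{Olv} F. W. J. Olver, \emph{Asymptotics and Special Functions}, Academic Press, 1974.
\bibitem{OAI1} OpenAI, \emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint (2026), github.com/openai/math.
\bibitem{OAI2} OpenAI, \emph{GOE bulk universality for fixed-degree random regular graphs}, preprint (2026), github.com/openai/math.
\bibitem{Pis} G. Pisier, \emph{Grothendieck's theorem, past and present}, Bull. Amer. Math. Soc. 49 (2012).
\bibitem{PW} Z. Pluha\v r and H. A. Weidenm\"uller, \emph{Universal quantum graphs}, Phys. Rev. Lett. 112 (2014).
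\bibitem{Rud} Z. Rudnick, \emph{GOE statistics on the moduli space of surfaces of large genus}, Geom. Funct. Anal. 33 (2023).
\bibitem{SYY} B. Stone, F. Yang and J. Yin, \emph{A random matrix model towards the quantum chaos transition conjecture}, arXiv:2312.07297.
\bibitem{Tan} G. Tanner, \emph{Unitary-stochastic matrix ensembles and spectral statistics}, J. Phys. A 34 (2001).
\bibitem{Tro} J. A. Tropp, \emph{Freedman's inequality for matrix martingales}, Electron. Commun. Probab. 16 (2011).
\bibitem{YY} H.-T. Yau and J. Yin, \emph{Delocalization of one-dimensional random band matrices}, arXiv:2501.01718.
\end{thebibliography}

\end{document}
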